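# Birch's theorem over function fields with linearly many variables, in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Hardy–Littlewood asymptotic formula, the Hasse principle and weak approximation for smooth hypersurfaces of degree $d$ in $n$ variables over $\mathbb F_q(t)$ in three ranges: for $n>2d$ if the characteristic is large; for $n>36d$ in every characteristic if $q\ge(d+3)^{47}$; and for $n\ge d^{O(d)}$ for every $q$. The first bound is within two of the best possible. We also show that the space of rational curves of any given degree on any smooth complex hypersurface with $n>2d$ is irreducible of the expected dimension. In every characteristic, every smooth hypersurface with $n>36d$ is separably rationally connected.

## 1. Introduction

Throughout, $d\ge3$ and $p$ is the characteristic of the ground field. We write $V_m$ for the space of polynomials in $t$ of degree at most $m$, which we also view as binary forms of degree $m$. The *Birch rank* of a form is the codimension, over an algebraic closure, of the common zero set of its first partial derivatives.

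### Previous results

Lê, Liu and Wooley [LLW] proved a Weyl-type estimate over $\mathbb F_q[t]$ for one-variable polynomials whose degree may exceed $p$. Their equidistribution conjecture has since been settled (see [CGLLW], [AB]). The central use of Weyl estimates is to count solutions of equations, as in Birch's theorem [Bi]. For a smooth hypersurface of general degree $d$ in $n$ variables over $\mathbb F_q(t)$, the asymptotic formula was known in the following cases.

* Lee [Le]: $p>d$ and $n>(d-1)2^d$.
* Hase-Liu [HL]: $p>d$, $n>2d(d-1)$ and $q$ large.
* Sawin [Sa], for sums of $d$-th powers only: $n\ge4d-5$, with $d\ge5$ and $p,q$ large.

I know of no such result for general forms when $p\le d$.

The geometric counterpart asks whether the space $\mathrm{Mor}_e(\mathbb P^1,X)$ of degree $e$ maps to a hypersurface $X$ is irreducible of the expected dimension. Riedl and Yang [RY] proved this for *general* complex $X$ with $n\ge d+3$. For *all* smooth $X$, the results of Browning–Vishe [BV] and Browning–Sawin [BS] need $n$ exponential in $d$.

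A smooth Fano variety in characteristic $p$ need not be separably rationally connected [WaWi]. For Fano hypersurfaces the property was known when $X$ is general [Zh], when $p>d$ [STZ], for cubics, and for quartics with $n\ge13$ [BMR].

### New results

Let $F\in\mathbb F_q[t][x_1,\dots,x_n]$ be a form of degree $d$ with coefficients in $V_H$ and Birch rank $\beta$. If $F=0$ is smooth, then $\beta\ge n-1$, and $\beta=n$ when $p\nmid d$. Put $m=de+H$.

Let $O_v$ be the completed local ring at a place $v$ of $\mathbb F_q(t)$, and put $\mathcal O=\prod_vO_v$. Embed $V_l$ in $\mathcal O$ by $f_v=f$ for finite $v$ and $f_\infty=t^{-l}f$. Likewise put $F_v=F$ for finite $v$ and $F_\infty=t^{-H}F$. Let $\Omega=\prod_v\Omega_v$, where $\Omega_v\subset O_v^n$ is nonempty, compact and open, and equals $O_v^n$ for almost all $v$. For $f\in V_m$ define
$$N(e,f)=\#\{x\in V_e^n\cap\Omega:F(x)=f\},$$
$$\sigma_v=\lim_{l\to\infty}q^{l\deg v}\operatorname{vol}\{x\in\Omega_v:F_v(x)\equiv f_v \bmod \pi_v^l\},$$
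where $\pi_v$ is a uniformizer and $O_v^n$ has volume $1$.

**Theorem 1.** *Suppose that one of the following holds:*

* (a) $\beta\ge2d+1$, $p\ge5d^3$ *and* $q\ge(d+3)^{90d}$;
* (b) $\beta\ge36d$ *and* $q\ge(d+3)^{47}$, *with $p$ arbitrary*;
* (c) $\beta\ge5d^2(pd^4)^d$, *with $q$ arbitrary.*

*Then $\prod_v\sigma_v$ converges absolutely, and there is $\delta>0$ such that, uniformly in $e$ and $f$,*
$$N(e,f)=q^{n(e+1)-m-1}\Big(\prod_v\sigma_v+O(q^{-\delta e})\Big).$$
*If $F=0$ is smooth, it satisfies the Hasse principle and weak approximation.*

By (b) and (c), the condition $\beta\ge(d+3)^{52d}$ suffices for every $q$.

**Theorem 2.** *Let $X\subset\mathbb P^{n-1}$ be any smooth hypersurface of degree $d$ over an algebraically closed field, and let $e\ge1$.*

* (a) *If $n\ge2d+1$, and $p=0$ or $p>de$, then $\mathrm{Mor}_e(\mathbb P^1,X)$ is irreducible of the expected dimension $e(n-d)+n-2$.*
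* (b) *If $n\ge36d+1$ and $p>0$, the same holds for all $e\ge e_0(d,n,p)$, and the general such map is very free. In particular, $X$ is separably rationally connected.*

The bound $2d+1$ is within two of optimal in both theorems. Indeed, for $p\nmid d$ the nonsingular form $\sum(-1)^ix_i^d$ vanishes on a subspace of dimension $\lfloor n/2\rfloor$. If $4\le n\le2d-2$, this dimension exceeds $n-d$, so the subspace alone contributes too many solutions for large $e$. I do not obtain a linear bound for small $q$, and for $p>d$ the results of [Le] and [HL] still cover some cases not covered here.

### Method

Following Pugin and Sawin (see [Sa]), we treat each exponential sum in the circle method as a complete sum over a finite field, controlled by a Birch rank. Earlier work bounds this rank for each frequency separately. We bound instead the *dimension of the set of frequencies of small rank* (Theorem 3). If that set were large, substitutions that do not increase rank would carry it onto all frequencies at a smaller scale, where the generic rank is known.

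The second new ingredient is a Weyl inequality for forms in many variables over every finite field (Theorem 4).

The only deep input is the point count (4.1). We also use the Lang–Weil estimate and standard forms of Bézout's inequality [Fu, §12.3].

## 2. Ranks of frequencies

In §§2–3 the constant field $k$ is algebraically closed, and $\beta\ge1$. Every component of a closed cone contains the origin. Hence, for closed cones $Z,Z'$ in a vector space and a linear map $\iota$ into that space,
$$\operatorname{codim}(Z\cap Z')\le\operatorname{codim}Z+\operatorname{codim}Z',\qquad\operatorname{codim}\iota^{-1}Z\le\operatorname{codim}Z.\tag{2.1}$$
In particular, restricting a form to a subspace does not increase its Birch rank.

A *frequency* is a linear functional $\alpha\in V_m^*$, where $m=de+H$. Let $c_e(\alpha)$ be the Birch rank of the form $\alpha(F(x))$ on $V_e^n$. It is the codimension of
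$$Z(\alpha)=\{x\in V_e^n:\ \alpha(y\,\partial_iF(x))=0\text{ for all }y\in V_e\text{ and all }i\}.$$
For an integer $c\ge0$ put $B_e(c)=\{\alpha:c_e(\alpha)\le c\}$.

**Theorem 3.** *There is $C=C(d,p,H)\ge0$ such that the following hold for all $e,c\ge0$.*

* (a) *If $p=0$ or $p>de$, then $\dim B_e(c)\le d\lfloor c/\beta\rfloor+H$.*
* (b) *If $p\ge5d^3$, then $\dim B_e(c)\le(1-\frac1{5d})^{-1}dc/\beta+C$.*
* (c) *In every characteristic, $\dim B_e(c)\le11dc/\beta+C$.*

For $0\le M\le e$, call a map $\varphi:V_{dM+H}\to V_{de+H}$ *admissible* if $\varphi(f)=a^{d-1}bf$ with $a,b\in V_{e-M}$. When $H=0$ we also allow $\varphi(f)=a^{d-1}b\cdot\omega f$, where $\omega\in\mathrm{SL}_2(k)$ acts on binary forms. Composites of admissible maps are admissible.

**Lemma 2.1.**

1. *$B_e(c)$ is a closed cone.*
2. *$c_e(\alpha+\alpha')\le c_e(\alpha)+c_e(\alpha')$.*
3. *$c_M(\alpha\circ\varphi)\le c_e(\alpha)$ for admissible $\varphi$.*
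4. *Some $\alpha$ has $c_e(\alpha)\ge\beta(e+1)$.*

*Proof.* (1) The dimension of the cone $Z(\alpha)$ is its local dimension at $0$, which is upper semicontinuous in $\alpha$.

(2) Apply (2.1) to $Z(\alpha)\cap Z(\alpha')\subset Z(\alpha+\alpha')$.

(3) Put $\iota(x)=a\cdot\omega x$, with $\omega=1$ if $H>0$. Then $\varphi(y\,\partial_iF(x))=(b\cdot\omega y)\,\partial_iF(\iota x)$. So $\iota^{-1}Z(\alpha)\subset Z(\alpha\circ\varphi)$, and (2.1) applies.

(4) Choose distinct $z_0,\dots,z_e\in k$ at which the specialization of $F$ has Birch rank $\beta$. Take $\alpha(f)=\sum f(z_j)$. The vectors $x(z_j)$ form a coordinate system on $V_e^n$, so the Birch ranks add. ∎

Call a subspace $W\subset V_m$ *$(M,j)$-avoidable* if there are admissible maps $\varphi_1,\dots,\varphi_j:V_{dM+H}\to V_m$ with $\bigcap_i\varphi_i^{-1}W=0$.

**Lemma 2.2.** *Let $T$ be the tangent space at a smooth point of an irreducible component $B$ of $B_e(c)$. If $W=T^\perp\subset V_m$ is $(M,j)$-avoidable, then $jc\ge\beta(M+1)$.*

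*Proof.* The linear map $(\alpha_i)\mapsto\sum_i\alpha_i\circ\varphi_i$ sends $B^j$ into $B_M(jc)$. By duality it sends $T^j$ onto $V_{dM+H}^*$, so its restriction to $B^j$ is dominant. Since $B_M(jc)$ is closed, it is the whole space. Now apply Lemma 2.1(4). ∎

## 3. Proof of Theorem 3

### Reduction to constant coefficients

Translate $t$ so that $F_0=F(0,x)$ has Birch rank $\beta$. The sets $B_e(c)$ attached to the forms $F(st,x)$, for $s\in k$, make up a closed family of cones in $V_m^*$. They are isomorphic for $s\ne0$. The fibre at $s=0$ is the preimage of the set attached to $F_0$ under the restriction map $V_m^*\to V_{de}^*$. By semicontinuity, the dimension for $F$ exceeds the dimension for $F_0$ by at most $H$. We may therefore assume $H=0$.

Fix $B$ and $W\subset V_{de}$ as in Lemma 2.2. Put $\kappa=\dim B=\operatorname{codim}W$, and assume $\kappa\ge1$.

### Descent

For a finite-dimensional subspace $U\subset k[t]$, let $r(U)$ be the largest dimension of its image in $k[t]/(t-z)^d$ as $z$ ranges over $k$. The maximum is attained for all but finitely many $z$. Put $W_e=W$, and successively choose a general $z$ and define
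$$W_{M-1}=\{f\in V_{d(M-1)}:(t-z)^df\in W_M\}.$$
Then $W_M$ is the preimage of $W$ under an admissible map, and
$$\dim W_{M-1}=\dim W_M-r(W_M),\qquad r(W_{M-1})\le r(W_M).\tag{3.1}$$
The inequality holds because $(t-z)^d$ is a unit at a general point. By (3.1), the codimension of $W_M$ in $V_{dM}$ is a nonnegative concave function of $M$. For $e\ge1$ this gives
$$\operatorname{codim}W_M\ge\kappa M/e.\tag{3.2}$$

Let $L_0$ be the field of constants of the derivation $\partial/\partial t$ on $k(t)$. It is $k$ if $p=0$, and $k(t^p)$ otherwise. Elements that are linearly independent over $L_0$ have nonzero Wronskian. Therefore
$$r(U)\ge\min(d,\ \dim_{L_0}L_0U).\tag{3.3}$$

**Proof of (a).** Here elements of $V_{de}$ that are independent over $k$ remain independent over $L_0$. By (3.1) and (3.3), $\dim W_M=\max(0,dM+1-\kappa)$. Thus $W_M=0$ for $M=\lceil\kappa/d\rceil-1$. Lemma 2.2 gives $c\ge\beta\lceil\kappa/d\rceil$. ∎

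**Proof of (b).** Let $M_0$ be the largest $M$ with $r(W_M)<d$. It exists because $r(W_0)\le1$. The codimension of $W_{M_0}$ is still $\kappa$, so $\kappa\le dM_0+1$.

Polynomials whose degrees are distinct modulo $p$ are independent over $L_0$. By (3.3), the degrees occurring in $W_{M_0}$ therefore lie in at most $d-1$ classes modulo $p$. Hence
$$w:=\dim W_{M_0}\le(d-1)(dM_0/p+1)\le M_0/(5d)+d.$$
Each further step lowers the dimension until it reaches zero. So Lemma 2.2 gives $c/\beta\ge M_0-w$, an inequality which is trivial if $M_0<w$. Thus $c/\beta\ge(1-\frac1{5d})M_0-d$, and (b) follows. ∎

### Small characteristic

When $p$ is small the descent can lose too much, and we need two further lemmas. The first is known (see, for example, [WaWe, Lemma 5.1]). We include the proof to show that it works in every characteristic.

**Lemma 3.1.** *Let a connected algebraic group act irreducibly on $V$, and let $U,U'\subset V$ be subspaces. For a general group element $\omega$, we have $\dim(U\cap\omega U')\le\dim U\cdot\dim U'/\dim V$.*

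*Proof.* Fix $U'$, and let $\phi(U)$ be the generic value of the left side. The function $\phi$ is invariant under the group, and
$$\phi(U_1+U_2)+\phi(U_1\cap U_2)\ge\phi(U_1)+\phi(U_2).$$
So the nonzero subspaces maximizing $\phi(U)/\dim U$ are closed under sums. The largest one is invariant, hence equals $V$. ∎

**Lemma 3.2.** *Let $\nu$ be the least power of $p$ with $\nu\ge d$. If $r(U)\le d/2$, there is $b\in V_{\nu-1}$ such that no nonzero $f$ has both $f\in U$ and $bf\in U$.*

*Proof.* We may assume $U\ne0$. Let $L=k(t^\nu)$, and let $f_1,\dots,f_w\in U$ be an $L$-basis of $LU$. The sums $\sum g_i(t^\nu)f_i$ with $\deg g_i<s$ form a space of dimension $ws$ and have degree at most $\nu s+O(1)$.

Each $g_i(t^\nu)$ is constant modulo $(t-z)^d$. So vanishing to order $d$ at a point $z$ imposes at most $r(U)$ conditions on this space. Vanishing to order $d$ at $\nu s/d+O(1)$ points forces an element to be zero. Letting $s\to\infty$, we obtain $w\le r(U)\nu/d\le\nu/2$.

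Identify $k(t)$ with $L^\nu$ using the basis $1,t,\dots,t^{\nu-1}$. The quotients $u'/u$ with $u,u'\in LU$ and $u\ne0$ are values of a rational map in $2w$ variables that is invariant under scaling. As $2w-1<\nu$, some nonzero polynomial over $L$ vanishes on all of them. Since $k$ is infinite, this polynomial is nonzero at some $b\in k^\nu=V_{\nu-1}$. ∎

**Proof of (c).** We may assume that $p>0$ and that $\kappa$ is large in terms of $d$ and $p$. The implied constants depend only on $d$ and $p$.

*Step 1: pass to an irreducible representation.* Let $N+1$ be the largest integer not exceeding $de+1$ of the form $ap^i$ with $1\le a\le p$. Then $N\ge de/2$.

The group $\mathrm{SL}_2(k)$ acts irreducibly on $V_N$. Indeed, a nonzero submodule contains a nonzero translation-invariant polynomial, hence contains $1$, hence contains every $(t-z)^N$. These span $V_N$, because no $\binom Nl$ with $0\le l\le N$ is divisible by $p$, by Lucas' theorem.

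Put $e_1=\lceil N/d\rceil$ and $W'=W_{e_1}\cap V_N$. Write the codimension of $W'$ in $V_N$ as $\tau(N+1)$. By (3.2),
$$\tau(N+1)\ge\kappa/2-d>0.\tag{3.4}$$

*Step 2: intersect translates.* Put $j=\lfloor2/\tau\rfloor$. Since $-\log(1-\tau)\ge2\tau/(2-\tau)$, we have $(1-\tau)^j\le\exp(-2)<0.136$. By Lemma 3.1 there are $\omega_1,\dots,\omega_j\in\mathrm{SL}_2(k)$ with
$$\dim\bigcap_i\omega_i^{-1}W'\le0.136(N+1).$$
Put $\rho=de_1-N<d$ and $e_2=e_1-\rho$. Let $\ell$ be the linear form vanishing at $\infty$. The composite
$$V_{de_2}\subset V_N\xrightarrow{\ \omega_i\ }V_N\subset V_{de_1}$$
is $f\mapsto(\omega_i\ell)^{(d-1)\rho}\,\ell^\rho\,\omega_if$, which is admissible. So $U=V_{de_2}\cap\bigcap_i\omega_i^{-1}W'$ is the intersection of the preimages of $W$ under $j$ admissible maps.

*Step 3: remove what remains.* Apply the descent to $U$ for $u=\lceil0.272(N+1)/d\rceil$ steps, down to level $e_3=e_2-u$. By (3.1),
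$$u\cdot r(U_{e_3})\le\dim U\le ud/2.$$
Choose $b$ for $U_{e_3}$ by Lemma 3.2, and put $M=e_3-\nu$. The maps $f\mapsto f$ and $f\mapsto bf$ from $V_{dM}$ to $V_{de_3}$ are admissible. Hence $W$ is $(M,2j)$-avoidable, where $M\ge0.728(N+1)/d-O(1)\ge0$. By Lemma 2.2 and (3.4),
$$\frac c\beta\ge\frac{M+1}{2j}\ge\frac{\tau(M+1)}4\ge\frac{0.091\,\kappa}d-O(1).$$
Since $0.091>1/11$, this proves (c). ∎

### Height

The *height* $h(\alpha)$ of $\alpha\in V_m^*$ is the least $h\ge0$ such that $\alpha(gV_{m-h})=0$ for some nonzero $g\in V_h$. It is at most $m+1$ and is unchanged by field extension.

In the notation of [LLW], write $\alpha(f)=\operatorname{res}(\theta f)$. Then $h(\alpha)\le h$ says that $\operatorname{ord}\{g\theta\}<h-m-1$ for some nonzero $g$ with $\operatorname{ord}g\le h$.

**Lemma 3.3.** *Suppose that $\dim B_M(c)\le\kappa$ for all $M$. Then every $\alpha\in B_e(c)$ has $h(\alpha)\le d\kappa+H$.*

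*Proof.* Put $u=\lfloor\kappa\rfloor$. If $u>e$, use $h(\alpha)\le m+1$. Otherwise, the functionals $f\mapsto\alpha(bf)$ with $b\in V_u$ form a linear subspace of $B_{e-u}(c)$. This subspace has dimension at most $u$, so some nonzero $b$ satisfies $\alpha(bV_{m-du})=0$. Thus $h(\alpha)\le du$. ∎

## 4. Complete sums

Fix a nontrivial additive character $\psi$ of $\mathbb F_q$, and write $\mathbb E$ for an average. We use the Hooley–Katz estimate in the explicit form of Ghorpade and Lachaud [GL, Theorem 6.1]. It holds in every characteristic, and for hypersurfaces it gives the following.

*If $G$ is a form of degree $d$ in $N$ variables over $\mathbb F_q$, of Birch rank at least $c\ge3$, then*
$$\big|\#\{x\in\mathbb F_q^N:G(x)=0\}-q^{N-1}\big|\le19(d+3)^N(q-1)q^{N-1-c/2}.\tag{4.1}$$

(The projective hypersurface has singular locus of dimension at most $N-c-1$, so it is geometrically integral. The two constants in [GL] are at most $(d-1)^{N-1}$ and $18(d+3)^N$.)

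**Lemma 4.1.** *Let $P$ be a polynomial of degree at most $d$ on $\mathbb F_q^N$ whose degree $d$ part $G$ has Birch rank at least $c$. Then*
$$|\mathbb E\,\psi(P)|\le38(d+3)^{N+1}q^{1-c/2}.\tag{4.2}$$
*If $q\ge2d$, the same bound holds with $N$ replaced by $5c$.*

For $p\nmid d$ a sharper bound appears in [HL].

*Proof.* We may assume $c\ge3$. For $v\in\mathbb F_q$, the homogenization of $P-v$ restricts to $G$, so it has Birch rank at least $c$. Apply (4.1) to it and to $G$, subtract, and divide by $q-1$. This gives
$$|\#\{P=v\}-q^{N-1}|\le38(d+3)^{N+1}q^{N-c/2},$$
and (4.2) follows.

For the last claim, it suffices to find an $\mathbb F_q$-subspace of dimension at most $5c$ on which $G$ has Birch rank at least $c$. One then applies (4.2) on each coset.

First we find $3c$ vectors $y_i\in\mathbb F_q^N$ such that the directional derivatives $\partial_{y_i}G$ cut out a cone $Z$ of codimension at least $c$. Choose the $y_i$ one at a time, and track
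$$\Phi=\sum_Y(\deg Y)(2d^2)^{c-\operatorname{codim}Y},$$
where $Y$ runs over the geometric components of the current zero set that have codimension less than $c$. For random $y$, the form $\partial_yG$ vanishes on a given $Y$ with probability at most $1/q$. When it does not vanish, Bézout's theorem shows that the contribution of $Y$ is multiplied by at most $1/(2d)$. So some $y$ multiplies $\Phi$ by at most $1/d$. Initially $\Phi\le d^{3c}$. After $3c$ steps $\Phi\le1$, so no such $Y$ remains.

Next we find an $\mathbb F_q$-subspace $\Lambda$ of dimension at most $2c$ in which $Z\cap\Lambda$ has codimension at least $c$. Start with the whole space, and suppose $\dim\Lambda>2c$. By Bézout's inequality, $Z\cap\Lambda$ has at most $d^c$ components of codimension exactly $c$. Each has dimension greater than $c$, so a random $\mathbb F_q$-linear form vanishes on it with probability at most $q^{-c-1}$. Hence some $\mathbb F_q$-hyperplane of $\Lambda$ contains none of them. Replace $\Lambda$ by this hyperplane and repeat.

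Restrict $G$ to the span of $\Lambda$ and the $y_i$. The critical locus of the restriction meets $\Lambda$ inside $Z$. By (2.1), it has codimension at least $c$. ∎

## 5. A Weyl inequality over every finite field

Let $R=\mathbb F_q[t]$. A *phase of degree at most $l$* is a function $x\mapsto\sum_{|a|\le l}\gamma_a(x^a)$ on $R^N$, where each $\gamma_a:R\to\mathbb F_q$ is $\mathbb F_q$-linear. This class is closed under sums and $R$-affine substitutions. For $\alpha\in V_m^*$ put
$$\mu_e(\alpha)=\max_Q\big|\mathbb E_{x\in V_e^n}\psi\big(\alpha(F(x))+Q(x)\big)\big|,$$
where $Q$ runs over the phases of degree at most $d-1$. In §§5–6, implied constants may depend on $q$, $F$ and $\Omega$.

**Theorem 4.** *For every $q$, if $\beta\ge3$, then*
$$\mu_e(\alpha)\ll q^{-\eta h(\alpha)},\qquad\eta=\frac{\beta-2}{2d^2(pd^4)^d}.$$

Call $|\mathbb E\,\psi(P)|$ the *bias* of $P$. The next lemma replaces Weyl differencing.

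**Lemma 5.1.** *Let $P$ have bias $\xi$ on a finite vector space $V$. Let $A_1,\dots,A_s$ be maps from a nonempty finite set $U$ to $V$, and let $\varepsilon_i=\pm1$. Then for some $v_1,\dots,v_s\in V$, the function $\sum_i\varepsilon_iP(A_iu+v_i)$ has bias at least $\xi^s$ on $U$.*

*Proof.* For each $u$, the average of $\psi(\sum_i\varepsilon_iP(A_iu+v_i))$ over all $v_1,\dots,v_s$ is $\prod_i\mathbb E\,\psi(\varepsilon_iP)$. This does not depend on $u$ and has modulus $\xi^s$. Average over $u$ and take the best $v_i$. ∎

*Proof of Theorem 4.* For $1\le l\le d$ define
$$\Theta_l(T_1,T_2)=\prod_{\substack{0\le i\le l\\(l,i)\ne(d,1)}}(T_1^i-T_2^{l-i})\in\mathbb F_p[T_1,T_2].$$
Then $\Theta_l(t^{l-i},t^i)=0$ for every $i$ occurring in the product. On the other hand, $\theta_l:=\Theta_l(t^{d-1},t)$ is nonzero, since $i(d-1)=l-i$ forces $(l,i)=(d,1)$.

The polynomial $\Theta_l$ has degree less than $d^2$ in each variable. So $\deg\theta_l\le d^3$, and $\Theta_l$ is a sum of at most $pd^4$ signed monomials $\pm T_1^aT_2^b$.

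By *applying $\Theta_l$* to a phase $P(x,y)$ on $V_E^{2n}$, we mean using Lemma 5.1 with these signs and the maps $(x,y)\mapsto(t^ax,t^by)$ on $V_{E-d^2}^{2n}$. If $P$ has bias $\xi$, the result has bias at least $\xi^{pd^4}$. A term $\gamma(J(x,y))$, with $J$ bihomogeneous of bidegree $(i,j)$, becomes $\gamma(\Theta_l(t^i,t^j)J)$ plus a phase of degree less than $i+j$.

Extend $\alpha$ linearly to $R$, and put $G(x,y)=y\cdot\nabla F(x)$. Let $M$ be the largest integer such that
$$dM+d^3+H<h(\alpha)$$
and $u:=e-d^2-M$ is divisible by $d-1$. Then $M=h(\alpha)/d-O(1)$, and $u\ge0$ because $h(\alpha)\le m+1$. We may assume that $M$ is large.

Put $M'=M-(d-1)d^2$, and choose an irreducible $\pi\in R$ of degree $M'+1$. As $M$ is large, $\pi$ divides no $\theta_l$, and $F\bmod\pi$ has Birch rank $\beta$. Let $\gamma:R\to\mathbb F_q$ be reduction modulo $\pi$ followed by the trace.

*Step 1: isolate $G$.* For a maximizing $Q$, the phase $\alpha(F(x+y))+Q(x+y)$ has bias $\mu_e(\alpha)$ on $V_e^{2n}$. Applying $\Theta_d$ gives $\alpha(\theta_dG)$ plus a phase of degree less than $d$, on $V_{M+u}^{2n}$.

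*Step 2: change the frequency.* Consider the linear map $V_{du}\to V_{dM+H}^*$ sending $g$ to $f\mapsto\alpha(\theta_dgf)$. It is onto. Otherwise some nonzero $f\in V_{dM+H}$ has $\alpha(\theta_dfV_{du})=0$, which gives the contradiction $h(\alpha)\le m-du=dM+d^3+H$.

Choose $g$ mapping to the restriction of $\gamma$, and write $g=\sum_{i=0}^{d-1}t^{iu}b_i$ with $b_i\in V_u$. Use Lemma 5.1 with the $d$ maps $(x,y)\mapsto(t^{iu/(d-1)}x,\,b_iy)$ and plus signs. We obtain $\gamma(G)$ plus a phase of degree less than $d$, on $V_M^{2n}$.

*Step 3: make the lower terms periodic.* Apply $\Theta_{d-1},\dots,\Theta_1$ in turn. Just before $\Theta_l$ is applied, the phase has the form $\gamma(G')+Q'$, where $G'\in R[x,y]$ has degree at most $d$ and $Q'$ is a phase of degree at most $l$. Applying $\Theta_l$ multiplies the degree $d$ part of $G'$ by $\theta_l$, and lowers the degree of $Q'$ to at most $l-1$.

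We end with $\gamma(G'')$ plus a constant on $V_{M'}^{2n}\cong(R/\pi)^{2n}$. Its bias is at least $\mu_e(\alpha)^s$, where $s=d(pd^4)^d$. The degree $d$ part of $G''$ is $\theta_1\cdots\theta_dG$. This has Birch rank at least $\beta$ modulo $\pi$, because $\partial G/\partial y_i=\partial_iF$. By (4.2) over the field $R/\pi$,
$$\mu_e(\alpha)^s\ll q^{(M'+1)(1-\beta/2)}\ll q^{-(\beta-2)h(\alpha)/(2d)}.\qquad∎$$

## 6. Proof of Theorem 1

We first turn the dimension bound into a point count that is uniform in $e$.

**Lemma 6.1.** *Suppose that $\dim B_e(c)\le\kappa(c):=\lambda c+C$ for all $e$ and $c$, where $0<\lambda\le1/2$. Then, uniformly in $e$ and $c$,*
$$\#B_e(c)(\mathbb F_q)\ll(6d^3q^\lambda)^c.$$

*Proof.* Put $h=\lfloor d\kappa(2c)\rfloor+H$. By Lemmas 2.1 and 3.3, the difference of two elements of $B_e(c)$ has height at most $h$.

Suppose $e>2h$, and choose an irreducible $a\in R$ of degree $e-h$. Composition with $f\mapsto a^df$ maps $B_e(c)(\mathbb F_q)$ into $B_h(c)(\mathbb F_q)$, and this map is injective. Indeed, if two elements have the same image, their difference kills both $a^dV_{dh+H}$ and $gV_{m-h}$ for some nonzero $g\in V_h$. The binary forms $g$ and $a^d$ are coprime, and their degrees sum to at most $m$. So these two spaces span $V_m$.

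We may therefore assume $e\le2h$, so that $m\le2d^2c+O(1)$. We may also assume $c<n(e+1)$, since otherwise $B_e(c)$ is a vector space of dimension at most $\kappa(c)$.

Choose a general linear subspace $\mathbb P^c\subset\mathbb P(V_e^n)$ over $\overline{\mathbb F}_q$, and put
$$Y=\{([\alpha],[x])\in\mathbb P^m\times\mathbb P^c:x\in Z(\alpha)\}.$$
The projection $Y'\subset\mathbb P^m$ of $Y$ contains $\mathbb P(B_e(c))$. For $c'>c$, generality of $\mathbb P^c$ shows that the part of $Y$ on which $c_e(\alpha)=c'$ has dimension at most $\kappa(c')-1-(c'-c)\le\kappa(c)-1$. Hence $\dim Y'\le\kappa(c)-1$.

Under the embedding given by forms of bidegree $(1,d-1)$, the set $Y$ is a linear section of $\mathbb P^m\times\mathbb P^c$. So the degrees of its components sum to at most
$$\Delta=\binom{m+c}c(d-1)^c.$$
The same bound holds for $Y'$. Indeed, let $H_1,H_2$ be the two hyperplane classes. If a component $Y_0$ of dimension $l$ has image of dimension $i$, that image has degree at most
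$$H_1^iH_2^{l-i}\cdot Y_0\le(H_1+(d-1)H_2)^l\cdot Y_0.$$

An affine variety of dimension at most $\kappa$ and total degree at most $\Delta$ has at most $\Delta q^\kappa$ points with coordinates in $\mathbb F_q$. Thus $\#B_e(c)(\mathbb F_q)\le1+\Delta q^{\kappa(c)}$. Finally, the binomial theorem gives
$$\binom{m+c}c\le\Big(1+\frac1{2d^2}\Big)^m(1+2d^2)^c\ll\big(3(1+2d^2)\big)^c,$$
so $\Delta\ll(6d^3)^c$. ∎

### Minor arcs

We claim that for some $\delta>0$, uniformly in $e$ and $h$,
$$\sum_{h(\alpha)>h}\mu_e(\alpha)\ll q^{-\delta h}.\tag{6.1}$$

In case (c) we have $\eta>2$. At most $q^{2h+1}$ frequencies have height at most $h$, so (6.1) follows from Theorem 4.

In case (a), Theorem 3(b) allows $\lambda=\frac12-\frac1{10d}$ in Lemma 6.1. In case (b), Theorem 3(c) allows $\lambda=\frac{11}{36}$. In both cases
$$q^{1/2-\lambda}\ge(d+3)^9>6d^3(d+3)^5.$$
By Lemmas 4.1 and 6.1, for a sufficiently small $\varepsilon>0$,
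$$\sum_\alpha\mu_e(\alpha)^{1-\varepsilon}\ll\sum_{c\ge0}(6d^3q^\lambda)^c\big((d+3)^5q^{-1/2}\big)^{(1-\varepsilon)c}\ll1.$$
Bounding the remaining factor $\mu_e(\alpha)^\varepsilon$ by Theorem 4 gives (6.1) with $\delta=\varepsilon\eta$.

### Major arcs

By orthogonality,
$$q^{m+1-n(e+1)}N(e,f)=\sum_{\alpha\in V_m^*}S(\alpha)\psi(-\alpha(f)),\qquad S(\alpha)=\mathbb E_{x\in V_e^n}1_\Omega(x)\psi(\alpha(F(x))).$$
The set $\Omega$ is defined by congruences modulo a fixed divisor, of degree $h_\Omega$ say. Expanding $1_\Omega$ in additive characters gives $S(\alpha)\ll\mu_e(\alpha)$.

For a character $\chi$ of $\mathcal O$, let $|\chi|$ be the degree of its conductor, and put
$$s(\chi)=\int_\Omega\chi\big((F_v(x_v))_v\big)\,dx.$$
For an effective divisor $D$ of degree at most $l+1$, the space $V_l$ maps onto the residues modulo $D$. This has two consequences when $0\le h\le e-h_\Omega$.

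* Restriction to $V_m$, written $\chi=\psi\circ\alpha$, is a bijection from $\{|\chi|\le h\}$ to $\{h(\alpha)\le h\}$. Injectivity uses $2h\le m+1$.
* Under this bijection, $S(\alpha)=s(\chi)$.

Letting $e\to\infty$ in (6.1), we find $\sum_{|\chi|>h}|s(\chi)|\ll q^{-\delta h}$. Now take $h=e-h_\Omega$ to obtain
$$q^{m+1-n(e+1)}N(e,f)=\sum_\chi s(\chi)\overline{\chi(f)}+O(q^{-\delta e}).$$
The series converges absolutely, and its terms factor over the places. By local orthogonality, the factor at $v$ is $\sigma_v$. This proves the asymptotic formula.

Finally, suppose that $F=0$ is smooth and has points in every completion, and take $f=0$. At finitely many prescribed places, let $\Omega_v$ be a small neighbourhood of a nonzero integral representative of a prescribed point. Hensel's lemma gives $\sigma_v>0$ for every $v$, so the absolutely convergent product is positive. Thus $N(e,0)\to\infty$, which gives the Hasse principle and weak approximation. ∎

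## 7. Proof of Theorem 2

Let $F$ define $X$, so that $H=0$. Put
$$\mathcal C=\{x\in V_e^n:F(x)=0\}.$$
Every component of $\mathcal C$ has dimension at least $D_0=n(e+1)-de-1$. The space $\mathrm{Mor}_e(\mathbb P^1,X)$ is open in $\mathbb P(\mathcal C)$, and it is nonempty because $X$ contains a line. We will show that $\mathcal C$ is irreducible of dimension $D_0$. In case (b) we will also show that for some $x\in\mathcal C$ the map
$$V_{e-2}^n\to V_{de-2},\qquad y\mapsto y\cdot\nabla F(x)\tag{7.1}$$
is onto.

These conditions are constructible in the coefficients of $F$. Spread $X$ out to a smooth hypersurface over a finitely generated ring, inverting $(de)!$ in case (a). It then suffices to treat the closed points, whose residue fields are finite. We fix $e$ and let $q\to\infty$ through extensions of such a field. Implied constants are now independent of $q$. By Lang–Weil, the claim about $\mathcal C$ follows once we show
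$$q^{-D_0}\#\mathcal C(\mathbb F_q)=\sum_\alpha S(\alpha)=1+o(1),\qquad S(\alpha)=\mathbb E_x\psi(\alpha(F(x))).\tag{7.2}$$

If $c_e(\alpha)=c\ge3$, then (4.1) gives $\sum_{a\in\mathbb F_q^\times}S(a\alpha)\ll q^{1-c/2}$. The frequencies of rank $c$ therefore contribute $O(q^{\dim B_e(c)-c/2})$. So (7.2) holds provided that every nonzero frequency has rank at least $3$ and $\dim B_e(c)<c/2$ for all $c\ge1$.

**Proof of (a).** Here $\beta=n>2d$, and both conditions follow from Theorem 3(a). ∎

In case (b) we have $\beta\ge36d\ge108$, and we must remove the additive constant from Theorem 3(c). For $j\in\{0,2\}$ and $\alpha\in V_{de-j}^*$, let $c^{(j)}(\alpha)$ be the codimension of
$$Z^{(j)}(\alpha)=\{x\in V_e^n:\alpha(y\cdot\nabla F(x))=0\text{ for all }y\in V_{e-j}^n\}.$$
Thus $c^{(0)}=c_e$.

**Lemma 7.1.** *Let $e\ge e_0(d,n,p)$. Then every nonzero $\alpha$ has $c^{(j)}(\alpha)\ge\beta$, and $\dim\{\alpha:c^{(j)}(\alpha)\le c\}\le0.31c$ for all $c\ge0$.*

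*Proof.* By (2.1), any extension of $\alpha$ to $V_{de}$ has rank at most $c^{(j)}(\alpha)+2n$. Since $11/36<0.31$, Theorem 3(c) gives the dimension bound for all $c\ge c_0$, for some $c_0=c_0(d,n,p)\ge\beta$.

Suppose that $c^{(j)}(\alpha)<c_0$. By Lemma 3.3 applied to an extension, $\alpha$ factors through the residues modulo a divisor $D=\sum m_z[z]$ of bounded degree. Take $D$ minimal. Then the pairing $(y,w)\mapsto\alpha(yw)$ on residues modulo $D$ is nondegenerate. For large $e$ the space $V_{e-j}$ maps onto these residues, so
$$Z^{(j)}(\alpha)=\{x:\nabla F(x)\equiv0\bmod D\}.$$

Choose a subspace $\Lambda\subset k^n$ of dimension $\beta$ on which $\nabla F$ vanishes only at $0$. For $x\in V_e\otimes\Lambda$ we have $\operatorname{ord}_z\nabla F(x)=(d-1)\operatorname{ord}_zx$. By (2.1),
$$c^{(j)}(\alpha)\ge\beta\sum_z\lceil m_z/(d-1)\rceil,$$
where $z$ runs over the support of $D$. This proves the first claim. The frequencies with given multiplicities $m_z$ depend on at most
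$$\sum_z(m_z+1)\le d\sum_z\lceil m_z/(d-1)\rceil$$
parameters. So for $c<c_0$ the dimension is at most $dc/\beta\le c/36$. ∎

**Proof of (b).** The case $j=0$ of Lemma 7.1 gives (7.2), so $\mathcal C$ is irreducible of dimension $D_0$. Now put
$$\mathcal T=\{(x,y)\in\mathcal C\times V_{e-2}^n:y\cdot\nabla F(x)=0\},\qquad D_1=D_0+n(e-1)-(de-1).$$
By orthogonality,
$$q^{-D_1}\#\mathcal T(\mathbb F_q)=\sum_{\alpha\in V_{de}^*}\ \sum_{\alpha'\in V_{de-2}^*}\mathbb E_{x,y}\,\psi\big(\alpha(F(x))+\alpha'(y\cdot\nabla F(x))\big).$$
Consider a term with $c^{(0)}(\alpha)=c$ and $c^{(2)}(\alpha')=c'$. Averaging over $y$ first restricts $x$ to $Z^{(2)}(\alpha')$, so the term is $O(q^{-c'})$. Averaging over $x$ first and using (4.2) shows that it is $O(q^{-0.49c})$, since $c=0$ or $c\ge108$.

Put $w=\max(0.49c,c')$, which is positive unless $\alpha=0$ and $\alpha'=0$. By Lemma 7.1, the number of terms with the given $c$ and $c'$ is $O(q^{0.31(c+c')})=O(q^{0.95w})$. Each is $O(q^{-w})$, so the whole sum is $1+o(1)$. Hence $\dim\mathcal T=D_1$.

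If (7.1) failed to be onto at every point of $\mathcal C$, we would have $\dim\mathcal T>D_1$. So it is onto at some point, and hence at a general point $x$. Such an $x$ defines a morphism $\phi:\mathbb P^1\to X$ of degree $e$. Since $X$ is smooth, there is an exact sequence
$$0\to\mathcal E\to\mathcal O_{\mathbb P^1}(e)^n\xrightarrow{\ \nabla F(x)\ }\mathcal O_{\mathbb P^1}(de)\to0,$$
and $\phi^*T_X$ is a quotient of $\mathcal E$ by the Euler sequence. Surjectivity of (7.1) says that $H^1(\mathcal E(-2))=0$. Therefore $H^1(\phi^*T_X(-2))=0$, which means that $\phi$ is very free. A smooth projective variety containing a very free curve is separably rationally connected [Ko, IV.3.7]. ∎
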